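\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hh}{H}

\renewcommand{\P}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\ke}{{\mathcal E}}
\newcommand{\kf}{{\mathcal F}}
\newcommand{\ki}{{\mathcal I}}
\newcommand{\kj}{{\mathcal J}}
\newcommand{\kl}{{\mathcal L}}
\newcommand{\kn}{{\mathcal N}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\kq}{{\mathcal Q}}
\newcommand{\kx}{{\mathcal X}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Limits of the trivial bundle on $\P^4$]{Additive polynomials and
limits of\\ the trivial rank two bundle on $\P^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that in every positive characteristic the trivial vector bundle of
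rank two on $\P^4$ specializes to an indecomposable vector bundle. This gives
a negative answer, on $\P^4$ and in positive characteristic, to Peskine's
question on limits of split bundles. The family can also be realized over
discrete valuation rings of mixed characteristic. As a consequence, smooth
complete intersection surfaces in $\P^4$ can specialize to smooth surfaces
which are not complete intersections. The bundle is obtained from six explicit
additive polynomials in two variables.
\end{abstract}

\maketitle
\thispagestyle{empty}
\tableofcontents
\vskip1cm

\section*{Introduction}

By the criterion of Horrocks \cite{ho}, a vector bundle on $\P^n$ is a direct
sum of line bundles exactly when it has no intermediate cohomology. For
$n\ge 2$ splitting is an open condition in families. A question going back to
C.~Peskine asks whether, for bundles of rank two and $n\ge 3$, it is also a
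closed condition. The basic case is that of a family whose general member is
trivial. Through the Serre correspondence, the question is tied to the problem
of deciding whether a smooth limit of complete intersections of codimension
two is again a complete intersection. For space curves this problem is
discussed by Ellia and Hartshorne in \cite{eh}.

In \cite{ku}, N.~Mohan Kumar found a method for constructing bundles of rank
two in positive characteristic, which shows that the answer is negative on
$\P^3$ over such fields.

In \cite{kpr}, Mohan Kumar, Peterson and Rao gave a uniform construction of
these and of other bundles of low rank. It uses the Frobenius map to make a
relation hold on a thickened hypersurface. To our knowledge, no non--split
limit of split bundles of rank two has been recorded on $\P^n$ for $n\ge 4$,
in any characteristic. An example on $\P^n$ restricts to an example on
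$\P^{n-1}$, so the problem becomes harder as $n$ grows.

In this paper, we answer the question on $\P^4$ in every positive
characteristic. We construct a bundle of rank two on $\P^4\times\A^1$ which is
trivial over $\A^1\smallsetminus\{0\}$ and whose fibre over $0$ is
indecomposable, see \ref{main}. The starting point is a family of
infinitesimal subgroup schemes of $\G_a^2$ of order $p^4$, parametrized by a
binomial hypersurface, see \ref{six}. A suitable substitution turns it into a
family of multiple surfaces in $\P^4$, to which we apply the Serre
construction.

Our second result is that the same special fibre occurs over sufficiently
ramified discrete valuation rings of mixed characteristic, see Theorem
\ref{mixed}. In both settings it follows that, for all large $m$, some smooth
complete intersection of type $(m,m)$ in $\P^4$ has a smooth specialization
which is not arithmetically Cohen--Macaulay, see \ref{smooth}. We do not
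settle the question for families over a field of characteristic zero, nor on
$\P^n$ with $n\ge 5$.

Some of the ideas used here are borrowed. The use of Frobenius in
\ref{sublem}(b) follows \cite{ku} and \cite{kpr}, and it has a precursor in
the work of Tango \cite{ta}. Bundles were constructed from multiple structures
by Ferrand \cite{fe}. The simplest non--constant complete family of
infinitesimal subgroups, the pencil of all $\alpha_p\subset\alpha_p^2$, is the
one used by Moret-Bailly \cite{mb}. The proofs below do not depend on the
results of these five papers.
\vskip1cm

\section{Additive polynomials and associated ideals}\label{section1}

\textbf{Notation.}
Let $k$ be an algebraically closed field of characteristic $p>0$, and put
\[
h=1+p+p^2,\qquad\text{so that}\qquad h+p=(p+1)^2 .
\]
We consider the ring
\[
R=k[a,b,c,d,e]/(f),\qquad f=be^p-a^pd .
\]
Since $f$ is irreducible, $R$ is a domain. Its field of fractions is denoted
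by $K$. We also write $v_1,\dots,v_5$ for $a,b,c,d,e$, in this order, and we
put $R_i=R[v_i^{-1}]$.
\vskip5mm

\subsection{Monic pairs}\label{monic}
Let $A$ be a $k$--algebra. A polynomial in $A[z,w]$ is \textbf{additive} if it
is an $A$--linear combination of the monomials $z^{p^\nu}$ and $w^{p^\nu}$,
$\nu\ge0$. The $p$th power of an additive polynomial is additive.

Two additive polynomials $g,g'$ will be called a \textbf{monic pair} if $z$
and $w$ can be given positive integral weights with the following properties:
\begin{enumerate}
\item[(i)] each of $g,g'$ has a unique term of highest weight, and its
coefficient is a unit of $A$;
\item[(ii)] the monomials of these two terms are $z^{p^i}$ and $w^{p^j}$, in
some order, for some $i,j\ge0$.
\end{enumerate}
We call $p^{i+j}$ the \textbf{order} of the pair.
\vskip5mm

\subsection{Lemma}\label{division}
\textit{Let $g,g'$ be a monic pair in $A[z,w]$.}
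\begin{enumerate}
\item[(a)] \textit{$A[z,w]/(g,g')$ is a free $A$--module whose rank is the
order of the pair.}
\item[(b)] \textit{If $g''\in(g,g')$ is additive, then there are
$\alpha,\beta\in A$ such that $g''\equiv\alpha g+\beta g'$ modulo
$(g,g')^2$.}
\end{enumerate}

\begin{proof}
(a) The two leading monomials are coprime and their coefficients are units.
So $g,g'$ is a Gr\"obner basis, and the monomials $z^\sigma w^\tau$ with
$\sigma<p^i$, $\tau<p^j$ form a basis of the quotient.

(b) An additive monomial which is not in this basis is the leading monomial of
some $g^{p^\nu}$ or $(g')^{p^\nu}$. The other terms of that power are additive
and have smaller weight. By induction on the weight,
\[
g''=\sum_{\nu\ge0}\bigl(\alpha_\nu g^{p^\nu}+\beta_\nu (g')^{p^\nu}\bigr)+\rho ,
\qquad \alpha_\nu,\beta_\nu\in A,
\]
where the sum is finite and $\rho$ is a combination of basis monomials. Since
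$\rho\in(g,g')$, we have $\rho=0$. The terms with $\nu\ge1$ belong to
$(g,g')^2$.
\end{proof}
\vskip5mm

\subsection{The six polynomials}\label{six}
Put $\ell=aw-ez$ and $\ell'=bw^p-dz^p$. We define the additive polynomials
\begin{align*}
g_0&=z^{p^4},\\
g_1&=a^{ph}\,\ell-a^{p+p^3}c\,z^{p^2}-b^{p+1}z^{p^3},\\
g_2&=c^{p+1}z^{p^2}-a^{p^2}c^p\,\ell+b^p\,\ell',\\
g_3&=c^{p+1}w^{p^2}-e^{p^2}c^p\,\ell+d^p\,\ell',\\
g_4&=e^{ph}\,\ell-e^{p+p^3}c\,w^{p^2}-d^{p+1}w^{p^3},\\
g_5&=w^{p^4},
\end{align*}
and we let $I\subset R[z,w]$ be the ideal they generate. For $1\le i\le5$, the
polynomials $g_{i-1},g_i$ form a monic pair of order $p^4$ over $R_i$, as the
following table shows.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c|c}
i&v_i&\text{weights of }z,w&\text{leading term of }g_{i-1}&
\text{leading term of }g_i\\ \hline
1&a&1,\ p^4&z^{p^4}&a^{ph+1}w\\
2&b&1,\ p^2&-b^{p+1}z^{p^3}&b^{p+1}w^p\\
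3&c&1,\ 1&c^{p+1}z^{p^2}&c^{p+1}w^{p^2}\\
4&d&p^2,\ 1&-d^{p+1}z^p&-d^{p+1}w^{p^3}\\
5&e&p^4,\ 1&-e^{ph+1}z&w^{p^4}
\end{array}
\]

In order to compare the five pairs, we work over $K$. Put
\[
\mu=b/a^p=d/e^p,\qquad \lambda=\mu^{p+1},\qquad s=z/a,
\]
\[
\Pi=\ell-c\,s^{p^2}-\lambda s^{p^3},\qquad \Sigma=s^{p^4},\qquad
\mathfrak a=(\Pi,\Sigma)\subset K[z,w].
\]
We have $K[z,w]=K[s,\Pi]$. Hence $\mathfrak a$ has colength $p^4$, and the
classes of $\Pi$ and $\Sigma$ in $\mathfrak a/\mathfrak a^2$ are linearly
independent over $K$.
\vskip5mm

\subsection{Lemma}\label{generic}
\textit{One has $g_j\equiv\gamma_j'\Pi+\gamma_j''\Sigma$ modulo
$\mathfrak a^2$, where the vectors $\gamma_j=(\gamma_j',\gamma_j'')\in K^2$
are}
\begin{align*}
\gamma_0&=\bigl(0,\ a^{p^4}\bigr),\\
\gamma_1&=\bigl(a^{ph},\ 0\bigr),\\
\gamma_2&=\bigl(-a^{p^2}c^p,\ a^{p^2}\lambda^{p+1}\bigr),\\
\gamma_3&=\bigl(-e^{p^2}c^p,\ e^{p^2}\lambda^{p+1}+a^{-p^2}c^h\bigr),\\
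\gamma_4&=\bigl(e^{ph},\ -a^{-p^2}e^{p+p^3}c^{1+p^2}\bigr),\\
\gamma_5&=\bigl(0,\ e^{p^4}\bigr).
\end{align*}
\textit{In particular, all the $g_j$ belong to $\mathfrak a$.}

\begin{proof}
All congruences are taken modulo $\mathfrak a^2$, which contains $\Pi^p$ and
$\Sigma^p$. Taking successive $p$th powers of
$\ell=\Pi+cs^{p^2}+\lambda s^{p^3}$, we find
\[
\ell^p\equiv c^ps^{p^3}+\lambda^p\Sigma,\qquad
\ell^{p^2}\equiv c^{p^2}\Sigma,\qquad \ell^{p^3}\equiv0 .
\]
Since $w=es+\ell/a$, this gives
\begin{equation}\label{wpowers}
w^{p^2}\equiv e^{p^2}s^{p^2}+a^{-p^2}c^{p^2}\Sigma,\qquad
w^{p^3}\equiv e^{p^3}s^{p^3},\qquad w^{p^4}\equiv e^{p^4}\Sigma .
\end{equation}
From $b=\mu a^p$ and $d=\mu e^p$ we get $\ell'=\mu\ell^p$, and therefore
\[
b^{p+1}=\lambda a^{p+p^2},\quad d^{p+1}=\lambda e^{p+p^2},\quad
b^p\ell'=\lambda a^{p^2}\ell^p,\quad d^p\ell'=\lambda e^{p^2}\ell^p .
\]
Thus $g_0=a^{p^4}\Sigma$ and $g_1=a^{ph}\Pi$. The formulas for $g_4$ and $g_5$
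follow by inserting \eqref{wpowers}. Finally, let
\[
\Theta=c^{p+1}s^{p^2}-c^p\ell+\lambda\ell^p\equiv-c^p\Pi+\lambda^{p+1}\Sigma .
\]
Then $g_2=a^{p^2}\Theta$, and $g_3\equiv e^{p^2}\Theta+a^{-p^2}c^h\Sigma$ by
\eqref{wpowers}.
\end{proof}
\vskip5mm

\subsection{Determinants}\label{dets}
Let $D_i=\det(\gamma_{i-1},\gamma_i)$. Using $\lambda^{p+1}=\mu^{(p+1)^2}$ and
$ph+p^2=p(p+1)^2$, one obtains
\begin{gather*}
D_1=-a^{ph+p^4},\qquad D_2=b^{(p+1)^2},\qquad D_3=-c^{(p+1)^2},\\
D_4=-d^{(p+1)^2},\qquad D_5=e^{ph+p^4}.
\end{gather*}
So $D_i$ is a unit of $R_i$. We shall need two more determinants:
\begin{equation}\label{extra}
\det(\gamma_1,\gamma_3)=b^hd^p+a^{p+p^3}c^h,\qquad
\det(\gamma_1,\gamma_4)=-(ae)^{p+p^3}c^{1+p^2}.
\end{equation}
\vskip5mm

\subsection{Proposition}\label{charts}
\textit{For $1\le i\le5$ and $0\le j\le5$ there are
$\alpha_{ij},\beta_{ij}\in R_i$ such that}
\[
g_j\equiv\alpha_{ij}\,g_{i-1}+\beta_{ij}\,g_i \pmod{I^2R_i[z,w]}
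\quad\textit{and}\quad
\gamma_j=\alpha_{ij}\gamma_{i-1}+\beta_{ij}\gamma_i .
\]
\textit{Moreover, $\alpha_{41}$ and $\beta_{41}$ belong to the ideal
$(a,b)R_4$.}

\begin{proof}
By Lemma \ref{generic}, the ideal $(g_{i-1},g_i)K[z,w]$ is contained in
$\mathfrak a$. By Lemma \ref{division}(a) it has colength $p^4$, so it equals
$\mathfrak a$. Hence the class of $g_j$ in $R_i[z,w]/(g_{i-1},g_i)$ is an
$R_i$--torsion element. This module is free, and so
$g_j\in(g_{i-1},g_i)R_i[z,w]$. Lemma \ref{division}(b) now gives the
congruence.

Reading the congruence in $\mathfrak a/\mathfrak a^2$, we obtain the relation
between the vectors $\gamma$. By Cramer's rule,
$\alpha_{41}=\det(\gamma_1,\gamma_4)/D_4$ and
$\beta_{41}=-\det(\gamma_1,\gamma_3)/D_4$. The last assertion follows from
\eqref{extra}.
\end{proof}
\vskip5mm

\subsection{Remark}\label{group}
Over $\Spec R\smallsetminus\{0\}$, the ideal $I$ defines a finite flat
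subgroup scheme of $\G_a^2$ of order $p^4$. Where $a\ne0$, it is the fourth
Frobenius kernel of the smooth subgroup $\Pi=0$. Proposition \ref{charts} says
that its conormal bundle comes from the base, and \ref{dets} says that the
determinant of this bundle is trivial.
\vskip1cm

\section{Limits of the trivial bundle}\label{section2}

Let $S=k[t][x_0,\dots,x_4]$, graded by $\deg t=0$ and $\deg x_i=1$, and let
\[
P=\Proj S=\P^4\times\A^1,\qquad
P^\circ=\P^4\times(\A^1\smallsetminus\{0\}).
\]
For a sheaf $\ke$ on $P$ we write $\ke_0$ for its restriction to the fibre
$t=0$. We use the Serre construction in the following form, see
\cite[Theorem 1.1]{ar} or \cite[I.5.1]{oss}.

\subsection{Lemma}\label{serre}
\textit{Let $M$ be a smooth variety over $k$, and let $Z\subset M$ be a local
complete intersection of codimension two, with ideal sheaf $\kj$ and normal
bundle $\kn$. Let $\kl$ be a line bundle on $M$ such that
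$\det\kn\cong\kl|_Z$ and $\Hh^1(\kl^{-1})=\Hh^2(\kl^{-1})=0$. Then
\[
\Ext^1(\kj\otimes\kl,\ko_M)\cong\Hh^0(\ko_Z),
\]
and the middle term of an extension
\[
0\lra\ko_M\lra\kf\lra\kj\otimes\kl\lra0
\]
is locally free if and only if its class is a unit of $\Hh^0(\ko_Z)$. In this
case $\det\kf\cong\kl$ and $\kf|_Z\cong\kn$.}

\subsection{Main result.}\label{main}
\textit{For every prime $p$ there is a vector bundle $\ke$ of rank two on
$P=\P^4\times\A^1$ such that $\ke|_{P^\circ}\cong\ko_{P^\circ}^{\oplus2}$ and
$\ke_0$ is indecomposable.}
\vskip3mm

The subscheme $Z\subset P$ to which we apply Lemma \ref{serre} is constructed
in Section \ref{section3}. The triviality over $P^\circ$ is Proposition
\ref{general}, and the assertion about $\ke_0$ is Theorem \ref{special}.
\vskip1cm

\section{A family of multiple surfaces}\label{section3}

We are going to replace $a,\dots,e,z,w$ by homogeneous elements of $S$, with
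$a$ becoming a power of $t$. Two conditions have to be met. The form $f$ must
become divisible by $g_0^2$, and $g_0,g_1$ must have the same degree. We meet
both by making $f$ split into many factors of high multiplicity, and by
letting $z$ be the product of only some of these factors.

\subsection{The substitution}\label{subst}
Put
\[
r=(p-1)h^2,\qquad r'=p^4(p+1),\qquad \zeta=r'h^2,\qquad n=p^4\zeta .
\]
The number $r$ is prime to $p$, and $r-r'=p^3-p^2-p-1>0$. We may therefore
choose $r'$ distinct $r$th roots of unity
$\varepsilon_1,\dots,\varepsilon_{r'}\in k$. Let
\[
X=x_0^{p^2}x_1^{h^2-p^2},\qquad Y=t\,x_2^{h^2},\qquad
\varphi=\prod_{\nu=1}^{r'}(X-\varepsilon_\nu Y).
\]
The form $\varphi$ has degree $\zeta$ and divides $X^r-Y^r$. We define a
homomorphism of $k$--algebras $\psi:k[a,b,c,d,e,z,w]\to S$ by
\begin{align*}
a&\mapsto t^{p^4r},& b&\mapsto x_0^{p^7r},& c&\mapsto x_3^{\,n-p^2\zeta},&
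d&\mapsto x_2^{h^2p^5r},\\
e&\mapsto x_1^{(h^2-p^2)p^4r},& z&\mapsto\varphi,& w&\mapsto x_4^{\,n}. &&
\end{align*}
Let $G_j=\psi(g_j)$, and let $J=(G_0,\dots,G_5)\subset S$.
\vskip5mm

\subsection{Lemma}\label{sublem}
\begin{enumerate}
\item[(a)] \textit{The $G_j$ are homogeneous, $\deg G_0=\deg G_1=n$, and
\[
\deg G_{i-1}+\deg G_i-\deg\psi(D_i)=2n\qquad\text{for }1\le i\le5 .
\]}
\item[(b)] \textit{$\psi(f)\in J^2$.}
\end{enumerate}

\begin{proof}
(a) Give each of the seven variables the degree of its image under $\psi$.
Since $h^2-p^2=(p+1)^2(p^2+1)$, we have
\begin{gather*}
\deg a=0,\qquad \deg z=\zeta,\qquad \deg w=n,\qquad \deg e=n-\zeta,\\
\deg c=n-p^2\zeta,\qquad (p+1)\deg b=n-p^3\zeta,\qquad
\deg d=\deg b+p\deg e .
\end{gather*}
It follows that $f$, $\ell$, $\ell'$ and $g_0,\dots,g_5$ are homogeneous. The
degrees of $g_0,\dots,g_5$ are
\[
n,\quad n,\quad n+p\deg c,\quad n+p\deg c+p^2\deg e,\quad
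n+ph\deg e,\quad n+p^4\deg e .
\]
Both $\Pi$ and $\Sigma$ are homogeneous of degree $n$, and the entries of
$\gamma_j$ are homogeneous fractions of degree $\deg g_j-n$. Hence
$\deg D_i=\deg g_{i-1}+\deg g_i-2n$.

(b) We have $\psi(be^p)=X^{p^5r}$ and $\psi(a^pd)=Y^{p^5r}$, so that
\[
\psi(f)=(X^r-Y^r)^{p^5}.
\]
This is divisible by $\varphi^{p^5}$, hence by $\varphi^{2p^4}=G_0^2$.
\end{proof}
\vskip5mm

Let $Z\subset P$ be the subscheme defined by $J$, and let $\kj$ be its ideal
sheaf. For $1\le i\le5$, let $U_i\subset Z$ be the open subset where
$\psi(v_i)\ne0$.

\subsection{Proposition}\label{lci}
\begin{enumerate}
\item[(a)] \textit{$Z$ is a local complete intersection of codimension two,
supported on $\{\varphi=x_4=0\}$. The sets $U_i$ cover $Z$, and $G_{i-1},G_i$
generate $\kj$ at every point of $U_i$.}
\item[(b)] \textit{The normal bundle $\kn$ of $Z$ satisfies
$\det\kn\cong\ko_Z(2n)$.}
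\end{enumerate}

\begin{proof}
(a) All the $g_j$ lie in the ideal $(z,w)$, while $G_0$ and $G_5$ are powers
of $\varphi$ and $x_4$. So the support of $Z$ is $\{\varphi=x_4=0\}$, which
has pure codimension two. At a point of $Z$ one of $x_0,\dots,x_3$ is
non--zero. Hence $U_2,\dots,U_5$ already cover $Z$.

By Lemma \ref{sublem}(b), $\psi$ induces a ring homomorphism
$R[z,w]\to S/J^2$, and this homomorphism sends $I^2$ to zero. Applying it to
the congruences of Proposition \ref{charts}, we get the equations
\begin{equation}\label{trans}
G_j=\psi(\alpha_{ij})\,G_{i-1}+\psi(\beta_{ij})\,G_i
\qquad\text{in}\quad (J/J^2)[\psi(v_i)^{-1}].
\end{equation}
So $G_{i-1},G_i$ generate $\kj/\kj^2$ on $U_i$. By Nakayama's lemma they
generate $\kj$ at the points of $U_i$. As $P$ is smooth and $Z$ has
codimension two, they form a regular sequence there. In particular their
classes give a local basis of $\kn^{\vee}=\kj/\kj^2$.

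(b) By \ref{dets} and Lemma \ref{sublem}(a),
\[
\omega_i=\psi(D_i)^{-1}\,G_{i-1}\wedge G_i
\]
is a nowhere vanishing section of $(\det\kn^{\vee})(2n)$ over $U_i$. By
\eqref{trans}, the pair $G_{j-1},G_j$ is expressed in terms of $G_{i-1},G_i$
by the image of a matrix over $R_i$. By Proposition \ref{charts}, this matrix
also expresses $\gamma_{j-1},\gamma_j$ in terms of $\gamma_{i-1},\gamma_i$, so
its determinant is $D_j/D_i$. Therefore $\omega_i=\omega_j$ on $U_i\cap U_j$,
and the $\omega_i$ trivialize $(\det\kn^{\vee})(2n)$.
\end{proof}
\vskip1cm

\section{The general and the special fibre}\label{section4}

Since $\Hh^i(\ko_P(-2n))=0$ for $i=1,2$, Lemma \ref{serre} provides a vector
bundle $\kf$ of rank two on $P$ and an exact sequence
\begin{equation}\label{ext}
0\lra\ko_P\lra\kf\lra\kj(2n)\lra0 .
\end{equation}
We put $\ke=\kf(-n)$. Then $\det\ke\cong\ko_P$ and
$\ke^{\vee}|_Z\cong\kn^{\vee}(n)$.

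\subsection{Proposition}\label{general}
\textit{The restriction of $\ke$ to $P^\circ$ is trivial.}

\begin{proof}
Let $Z^\circ=Z\cap P^\circ=U_1$. Modulo $\varphi$, the form $G_1$ equals
$x_4^n$ times a power of $t$. So the common zeros of $G_0$ and $G_1$ in
$P^\circ$ are the points of $Z^\circ$. By Proposition \ref{lci}(a), $Z^\circ$
is then the complete intersection of these two forms of degree $n$, and we
have the Koszul sequence
\[
0\lra\ko_{P^\circ}\lra\ko_{P^\circ}(n)^{\oplus2}\lra\kj(2n)|_{P^\circ}\lra0 .
\]
It shows that $\Hh^0$ and $\Hh^1$ of $\kj|_{P^\circ}$ vanish, whence
$\Hh^0(\ko_{Z^\circ})=k[t,t^{-1}]$.

Now apply Lemma \ref{serre} on $P^\circ$. The class of the Koszul sequence and
the class of the restriction of \eqref{ext} are both units of $k[t,t^{-1}]$.
They differ by an automorphism of $\ko_{P^\circ}$, so the two middle terms are
isomorphic.
\end{proof}
\vskip5mm

\subsection{Theorem}\label{special}
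\textit{The bundle $\ke_0$ has $c_1=c_2=0$ and is indecomposable. Its
restriction to the line $L=\{x_1=x_3=x_4=0\}$ is not trivial.}

\begin{proof}
We regard $L$ as a line in the fibre $t=0$. Both $X$ and $Y$ vanish on it, so
$L\subset Z$. The class of $G_1$ therefore defines a section $\sigma$ of
\[
\kn^{\vee}(n)|_L\cong\ke_0^{\vee}|_L .
\]
The point $(1:0:0:0:0)$ of $L$ lies in $U_2$, where $G_1$ belongs to a local
basis of $\kn^{\vee}$. So $\sigma$ does not vanish at this point.

The point $(0:0:1:0:0)$ of $L$ lies in $U_4$, and $\psi(a)$ and $\psi(b)$
vanish there. By \eqref{trans} and the last assertion of Proposition
\ref{charts}, $\sigma$ vanishes at this point.

A section of a trivial bundle on $L$ is constant. Hence $\ke_0|_L$ is not
trivial.

The Chern classes are constant in the family, so $c_1(\ke_0)=c_2(\ke_0)=0$ by
Proposition \ref{general}. If $\ke_0$ were decomposable, it would be
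$\ko(i)\oplus\ko(-i)$ with $i^2=0$. Then it would be trivial, which we have
just excluded.
\end{proof}

This completes the proof of \ref{main}.
\vskip5mm

\subsection{Remark}\label{jump}
The splitting type on $L$ can be read off from \eqref{extra}. On $L\cap U_4$
we have $G_1=\psi(b/d)^h\,G_4$, and the only point of $L$ outside $U_2$ is
$(0:0:1:0:0)$. So $\sigma$ has a single zero, of order $\nu=h\deg b=p^7hr$,
and
\[
\ke_0|_L\cong\ko_L(\nu)\oplus\ko_L(-\nu).
\]
\vskip1cm

\section{Comparison with mixed characteristic}\label{section5}

The bundle $\ke$ differs from the trivial bundle only along a thickening of
the fibre $t=0$. This allows us to replace $k[t]$ by other rings.

\subsection{Theorem}\label{mixed}
\textit{There is an integer $N$ with the following property. Let $V$ be a
discrete valuation ring with residue field $k$ and uniformizer $\pi$, such
that $p\in\pi^{N+1}V$. Then there is a vector bundle $\ke_V$ of rank two on
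$\P^4_V$ whose generic fibre is trivial and whose special fibre is $\ke_0$.}
\vskip3mm

The hypothesis holds for $V=k[[t]]$, and also for the ring
$V=W(k)[p^{1/(N+1)}]$, which has characteristic zero.

\begin{proof}
Multiplying a trivialization of $\ke|_{P^\circ}$ by a power of $t$, we obtain
an exact sequence
\[
0\lra\ke\lra\ko_P^{\oplus2}\lra\kq\lra0
\]
in which $t^N\kq=0$ for some $N$. Let $V$ be as in the statement. The artinian
ring $V/\pi^{N+1}$ has characteristic $p$. By Cohen's structure theorem there
is an isomorphism $V/\pi^{N+1}\cong k[t]/t^{N+1}$ which sends $\pi$ to $t$ and
induces the identity of $k$. We use it to regard $\kq$ as a quotient of
$\ko^{\oplus2}$ on $\P^4_V$, and we let $\ke_V$ be the kernel. This sheaf is
flat over $V$, and its generic fibre is trivial.

Since $\pi^N\ko^{\oplus2}\subset\ke_V$, we have
$\pi^{N+1}\ko^{\oplus2}\subset\pi\ke_V$. Therefore
\[
\ke_V/\pi\ke_V\cong\overline{\ke}/\pi\overline{\ke},\qquad
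\overline{\ke}=\Ker\bigl((\ko/\pi^{N+1})^{\oplus2}\to\kq\bigr).
\]
The same formula, with $t$ in place of $\pi$, computes $\ke_0$. So the special
fibre of $\ke_V$ is $\ke_0$. A $V$--flat coherent sheaf with locally free
fibres is locally free.
\end{proof}
\vskip1cm

\section{Smooth specializations}\label{section6}

We now pass from bundles back to subvarieties, this time to smooth ones.

\subsection{Proposition}\label{smooth}
\textit{Let $V$ be as in Theorem \ref{mixed}. For every sufficiently large $m$
there is a closed subscheme $\kx\subset\P^4_V$, smooth of relative dimension
two over $V$, such that}
\begin{enumerate}
\item[(a)] \textit{the generic fibre is a complete intersection of two
hypersurfaces of degree $m$;}
\item[(b)] \textit{the special fibre $\kx_0$ is not arithmetically
Cohen--Macaulay, and so is not a complete intersection in $\P^4_k$.}
\end{enumerate}

\begin{proof}
Choose $m>0$ such that $\ke_0(m-1)$ is globally generated and
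$\Hh^1(\ke_0(m))=0$. Then the global sections of $\ke_0(m)$ generate its
$1$--jets at every point $x$. The sections which vanish at $x$ with a
differential of rank less than two form a subvariety of codimension $2+3=5$.
As $5>\dim\P^4$, a general section $\sigma_0$ is transversal to the zero
section.

By Nakayama's lemma $\Hh^1(\ke_V(m))=0$, so $\sigma_0$ lifts to a section of
$\ke_V(m)$. Let $\kx$ be the zero scheme of the lift. By the Jacobian
criterion, $\kx$ is smooth of relative dimension two along $\kx_0$. By
properness it is so everywhere. Its generic fibre is the zero scheme of a
section of $\ko(m)^{\oplus2}$. This proves (a), and it shows that $\kx_0$ is
not empty.

For (b), consider the exact sequence
\[
0\lra\ko\lra\ke_0(m)\lra\ki_{\kx_0}(2m)\lra0 .
\]
If $\kx_0$ were arithmetically Cohen--Macaulay, we would get
$\Hh^1_*(\ke_0)=\Hh^2_*(\ke_0)=0$. Since $\ke_0\cong\ke_0^{\vee}$, Serre
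duality would give $\Hh^3_*(\ke_0)=0$ as well. By the criterion of Horrocks
\cite{ho}, a bundle on $\P^4$ with $\Hh^i_*=0$ for $1\le i\le3$ is a direct
sum of line bundles. This contradicts Theorem \ref{special}.
\end{proof}
\vskip5mm

\subsection{Remark}\label{product}
The projective bundle $\P(\ke_V)$ is smooth and projective over $V$, with
generic fibre $\P^1\times\P^4$. Its special fibre is not a Fano variety.
Indeed, by \ref{jump}, the negative section of $\P(\ke_0|_L)$ has
anticanonical degree $5-2\nu<0$.
\vskip5mm

\subsection{Remark}\label{others}
Let $M$ be any projective variety over $k$ with $1\le\dim M\le4$. Choose a
finite morphism from $M$ onto a linear subspace of $\P^4$ containing $L$. On a
curve lying over $L$, the pull--back of $\ke_0$ has a quotient line bundle of
negative degree, so it is not trivial. Hence the trivial bundle of rank two on
$M$ specializes to a non--trivial vector bundle.
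\vskip5mm

\subsection{Example}(Characteristic two)\label{two}
For $p=2$ we have $h=7$, $r=49$ and $r'=48$. Taking for the $\varepsilon_\nu$
all the $49$th roots of unity other than $1$, we get
\[
X=x_0^4x_1^{45},\qquad Y=t\,x_2^{49},\qquad
\varphi=X^{48}+X^{47}Y+\dots+Y^{48},
\]
so that $Z$ is defined over the prime field. The general fibre of $Z\to\A^1$
is a complete intersection of two forms of degree $n=37632$, and
$\ke_0|_L\cong\ko_L(43904)\oplus\ko_L(-43904)$. We have made no attempt to
minimize these degrees.
\vskip1cm

\end{document}
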